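\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem \ref{thm:analytic}}
\newtheorem*{corA}{Corollary \ref{cor:class}}
\newtheorem*{thmB}{Theorem \ref{thm:groupoid}}
\newtheorem*{corB}{Corollary \ref{cor:irred}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\trdeg}{trdeg}

\title[Non-integrability of the double pendulum]{Specialisation of the Galois groupoid and non-integrability of the double pendulum}
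\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the planar double pendulum is not integrable, whatever its masses and lengths. It has no non-constant real-analytic first integral on any sufficiently high energy level. On every energy level its Galois groupoid is maximal and its general solution is irreducible. The proofs proceed by specialisation to infinite velocities.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Differential Galois theories and the double pendulum}

Galoisian proofs of non-integrability usually go through linear equations. Ziglin \cite{Z2}, then Morales-Ruiz and Ramis \cite{MR}, start from an explicit solution and study the variational equation along it. A recent success of this method is the planar $n$-body problem on the levels of its first integrals \cite{MPC}.

The non-linear theories of Umemura \cite{Um} and Malgrange \cite{Mal} attach a Galois groupoid to the equation itself. Casale computed it for the first Painlev\'e equation and related it to irreducibility \cite{Ca1,Ca2}. Casale and Weil \cite{CW} gave a criterion for it to be maximal, which again requires an algebraic solution. Casale and Davy \cite{CD} showed that the groupoid can only shrink under specialisation. One degenerate member of a family therefore gives a lower bound for the groupoid of the general member. They applied this to the Painlev\'e equations, for parameters outside a countable union of subvarieties.

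We apply this idea to the double pendulum. It consists of two rigid bodies in a vertical plane, the first hinged at a fixed point and the second hinged on the first. For a suitable origin of the angles, its kinetic and potential energies are
\begin{equation}\label{eq:DP}
\begin{aligned}
T&=\tfrac12\bigl(a\dot\theta_1^2+2c\cos(\theta_1-\theta_2)\dot\theta_1\dot\theta_2+b\dot\theta_2^2\bigr),\\
V&=A_1e^{i\theta_1}+A_2e^{i\theta_2}+\bar A_1e^{-i\theta_1}+\bar A_2e^{-i\theta_2},
\end{aligned}
\end{equation}
with $a,b>0$, $0\le c<\sqrt{ab}$ and $A_1,A_2\in\C$. We put $H=T+V$. For two point masses $m_1,m_2$ on rods of lengths $l_1,l_2$,
\[
a=(m_1+m_2)l_1^2,\quad b=m_2l_2^2,\quad c=m_2l_1l_2,\quad
A_1=-\tfrac12(m_1+m_2)gl_1,\quad A_2=-\tfrac12m_2gl_2 .
\]
Two cases are integrable. If $c=0$, the pendulums are independent. If $V=0$, the angular momentum is conserved.

All other cases are expected to be non-integrable. Burov \cite{Bu}, Dullin \cite{Du}, Moauro and Negrini \cite{MN} and Ivanov \cite{Iv} proved this near limiting values of the parameters, by splitting of separatrices. Bolotin and Negrini \cite{BN} proved it in a region of the parameter space by a variational method. The Morales--Ramis method is blocked by the lack of a suitable explicit solution. Stachowiak and Szumi\'nski \cite{SS} point out the resulting open problem and treat constrained variants. As far as we know, it has remained open for arbitrary masses and lengths, even for meromorphic first integrals.

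\subsection{The results}

Except in Corollary \ref{cor:class}, we assume throughout that
\[
c\neq0\qquad\text{and}\qquad V\neq0 .
\]
This holds for all positive $m_1,m_2,l_1,l_2,g$. A function on a real-analytic manifold is called \emph{meromorphic} if it is locally a quotient of complex-valued analytic functions.

\begin{thmA}
There is $E_0$ such that, for every $E>E_0$, every real-analytic or meromorphic first integral on the real level $H=E$ is constant.
\end{thmA}

\begin{corA}
The double pendulum has a real-analytic or meromorphic first integral independent of $H$ if and only if $c=0$ or $V=0$.
\end{corA}

In the algebraic category we obtain a result on every level, which excludes differential invariants of all orders.

\begin{thmB}
For every $E\in\C$, the Galois groupoid of the double pendulum on the complex level $H=E$ is maximal: it consists of all transformations preserving the transverse area form.
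\end{thmB}

\begin{corB}
On every energy level, the general solution is irreducible. It cannot be obtained by a finite succession of algebraic operations, linear differential equations, abelian functions and first-order differential equations.
\end{corB}

We do not prove that the topological entropy is positive for all parameters, and we give no value for $E_0$.

The specialisation argument of \cite{CD} is changed in two ways. First, our families come from rescaling the velocities of one fixed pendulum, so no value of the parameters has to be excluded. Second, the degenerate member is integrable and its own groupoid is small. The limit of the groupoids is much larger, because it also contains the first-order variation of the holonomy. That variation is given by two residues, proportional to $cA_1-aA_2$ and $cA_2-bA_1$, and these cannot both vanish.

Several ingredients are classical. Passing to the leading term of an invariant is Ziglin's device \cite{Z2}. The use of residues of the perturbation, and of Moser's normal form near a separatrix, goes back to Ziglin \cite{Z1}; see also Kozlov \cite{Ko}. The deduction of irreducibility adapts arguments of Casale \cite{Ca2} and the jet method of Pillay and Ziegler \cite{PZ}.

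\subsection{Organisation of the article}

Section 2 recalls the frame bundles and the Galois groupoid. Section 3 proves the specialisation theorem in the form we need. Section 4 computes the groupoid of the double pendulum and deduces irreducibility. Section 5 treats real-analytic first integrals.

\section{Frames and the Galois groupoid}

\subsection{The bundle of area-preserving frames}

Let $U$ be a connected complex symplectic surface. A \emph{frame} is a germ $r:(\C^2,0)\to U$ that pulls the symplectic form back to $d\xi\wedge d\eta$. The $k$-jets of frames form a principal bundle $P_k(U)$ over $U$. Its group $G_k$ is the connected algebraic group of $k$-jets of area-preserving germs of $(\C^2,0)$.

Area-preserving maps act on $P_k(U)$ by composition. Hence the Hamiltonian field $X_F$ of a function $F$ lifts to a field $X_F^{(k)}$. The vector $X_F^{(k)}(r)$ depends linearly on the $(k+1)$-jet of $F$ at $r(0)$. Every tangent vector to $P_k(U)$ at $r$ has this form.

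Now let $Y$ be a smooth irreducible algebraic threefold with a closed $2$-form $\Omega$ whose kernel is spanned by a vector field $X$. Let $u$ be a function with $X(u)\neq0$. After shrinking $Y$, the surfaces $u=\mathrm{const}$ are symplectic. Their frame bundles form an irreducible algebraic $G_k$-bundle $P_k(Y)$ over $Y$. The flow of $X/X(u)$ permutes these surfaces and preserves $\Omega$. It therefore induces an algebraic vector field $X_k$ on $P_k(Y)$.

\subsection{The Galois groupoid}

A \emph{differential invariant} of order $k$ is a rational first integral of $X_k$. The Galois groupoid of the foliation defined by $X$ consists of the transverse area-preserving germs that preserve all differential invariants. This is the transverse form of the definition by first integrals in \cite{CD}.

\begin{definition}
The Galois groupoid is \emph{maximal} if, for all $k\ge0$, every differential invariant of order $k$ is constant.
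\end{definition}

A point is \emph{general} if it lies outside a suitable countable union of proper subvarieties. We use the following theorem of Bonnet \cite[Theorem 1.1]{Bo}.

\begin{theorem}\label{thm:bonnet}
If a vector field on an irreducible complex variety has only constant rational first integrals, then the trajectory of a general point is Zariski dense.
\end{theorem}

The zeros and poles of a first integral are unions of trajectories. A non-constant differential invariant therefore restricts to a non-constant function on the frames of any open piece of a surface $u=u_0$. This restriction is preserved by the holonomy of the foliation.

\section{The specialisation theorem}

\subsection{The limit of an invariant}

Let $U$ be a connected complex symplectic surface. By a \emph{family} we mean a holomorphic map $(z,s)\mapsto g_s(z)$ from a neighbourhood of $U\times\{0\}$ in $U\times\C$ to $U$, such that each $g_s$ preserves area and $g_0$ is an automorphism.

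\begin{theorem}\label{thm:spec}
Let $f$ be meromorphic on a neighbourhood of $P_k(U)\times\{0\}$ in $P_k(U)\times\C$, and not a function of $s$ alone. There is a Lie algebra $\LL$ of holomorphic functions on $U$, for the Poisson bracket, with the following properties.
\begin{enumerate}
\item If a family $g_s$ preserves $f$, then $\LL$ is stable under $F\mapsto F\circ g_0$.
\item If a family $g_s=\mathrm{id}+s^jX_F+O(s^{j+1})$ with $j\ge1$ preserves $f$, then $F\in\LL$.
\item At some point of $U$, the $(k+1)$-jets of the elements of $\LL$ lie in a hyperplane.
\end{enumerate}
\end{theorem}

\begin{proof}
Expand $f=\sum f_ns^n$ as a Laurent series with coefficients meromorphic on $P_k(U)$. Let $f_\nu$ be the first non-constant coefficient, and put
\[
\tilde f=s^{-\nu}\Bigl(f-\sum_{n<\nu}f_ns^n\Bigr)=f_\nu+O(s),\qquad
\LL=\{F\ |\ X_F^{(k)}f_\nu=0\}.
\]
Then $\LL$ is a Lie algebra, and every family that preserves $f$ preserves $\tilde f$.

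Setting $s=0$ shows that $g_0$ preserves $f_\nu$, which gives (1). In the situation of (2),
\[
0=\tilde f\circ g_s-\tilde f=s^jX_F^{(k)}f_\nu+O(s^{j+1}),
\]
so $F\in\LL$. For (3), choose a frame $r$ at which $f_\nu$ is holomorphic and $df_\nu\neq0$. Then $F\mapsto (X_F^{(k)}f_\nu)(r)$ is a non-zero linear form on $(k+1)$-jets, and it vanishes on $\LL$.
\end{proof}

\subsection{A Lie algebra with arbitrary jets}

\begin{lemma}\label{lem:dense}
Let $U=\C^*\times(\C/2\pi\Z)$, with coordinates $(L,\theta)$ and form $dL\wedge d\theta$. If a Lie algebra $\LL$ of functions contains $e^{i\theta}/L$ and $e^{-i\theta}/L$, then its elements realise all finite jets at every point.
\end{lemma}

\begin{proof}
Put $e_{m,n}=e^{im\theta}L^{-n}$. With $\{\theta,L\}=1$,
\[
\{e_{m,n},e_{m',n'}\}=i(nm'-mn')\,e_{m+m',\,n+n'+1}.
\]
The bracket of $e_{1,1}$ and $e_{-1,1}$ gives $e_{0,3}\in\LL$. Suppose that $e_{m,n}\in\LL$ with $m\ge1$. Brackets with $e_{0,3}$ give $e_{m,n+4j}\in\LL$ for all $j\ge0$. If $n+4j\ne m$, a bracket with $e_{1,1}$ then gives $e_{m+1,n+4j+2}\in\LL$. So for each $m\ge1$ there are infinitely many $n$ with $e_{m,n}\in\LL$.

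A linear form on jets at a point $z$ can be written $F\mapsto (Q(-i\partial_\theta,-L\partial_L)F)(z)$ with $Q$ a polynomial. Its value on $e_{m,n}$ is $Q(m,n)e_{m,n}(z)$. If it vanishes on $\LL$, then $Q$ vanishes on a Zariski dense subset of $\C^2$, so $Q=0$.
\end{proof}

\section{The Galois groupoid of the double pendulum}

\subsection{The equations and a residue}

Put $\theta=\theta_1$, $\varphi=\theta_1-\theta_2$ and $u=e^{i\varphi}$. Let $L$ and $p$ be the momenta conjugate to $\theta$ and $\varphi$. With
\[
I=a+b+2c\cos\varphi,\qquad J=b+c\cos\varphi,\qquad D=ab-c^2\cos^2\varphi=bI-J^2,
\]
we have $T=(bL^2+2JLp+Ip^2)/2D$, and therefore
\begin{equation}\label{eq:vel}
D\dot\varphi=JL+Ip,\qquad I\dot\theta=L+J\dot\varphi,\qquad 2IT=L^2+D\dot\varphi^2 .
\end{equation}
The functions $I$ and $D$ are positive for real $\varphi$. The potential is
\[
V=v\,e^{i\theta}+v^*e^{-i\theta},\qquad v=A_1+A_2u^{-1},\qquad v^*=\bar A_1+\bar A_2u .
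\]

Since $c^2\neq ab$ and $(A_1,A_2)\ne(0,0)$, the numbers $cA_1-aA_2$ and $cA_2-bA_1$ are not both zero. The form of \eqref{eq:DP} is unchanged if we exchange the indices $1,2$ together with $a,b$. So we may and do assume that
\begin{equation}\label{eq:norm}
cA_1-aA_2\neq0 .
\end{equation}

Let $\Gamma$ be the smooth projective curve $y^2=-D$, a double cover of the $u$-line. It is connected because $D$ has simple zeros. Near $u=0$,
\begin{equation}\label{eq:y}
y=\pm\frac{c}{2u}\Bigl(1+\bigl(1-\tfrac{2ab}{c^2}\bigr)u^2+O(u^4)\Bigr).
\end{equation}
Let $Q$ be the point over $u=0$ with the minus sign. Let $Q^*$ be its image under $(u,y)\mapsto(1/u,y)$. Put
\[
\alpha=\frac{J-y}{I}\,d\varphi,\qquad \chi=\exp\Bigl(i\int\alpha\Bigr).
\]

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item The unit circle has two closed lifts to $\Gamma$. The integral of $\alpha$ over each of them has non-zero imaginary part.
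\item Every branch of $\chi$ is meromorphic at $Q$ and at $Q^*$. The residue of $v\chi\,y\,d\varphi$ at $Q$ and the residue of $v^*\chi^{-1}y\,d\varphi$ at $Q^*$ are non-zero.
\end{enumerate}
\end{lemma}

\begin{proof}
On the unit circle $y=\pm i\sqrt D$, so the imaginary part in (1) is $\mp\int_0^{2\pi}\sqrt D\,d\varphi/I$.

At $Q$ we have $J-y=c/u+b+O(u)$ and $I=c/u+a+b+O(u)$. Hence
\[
i\alpha=\Bigl(1-\frac ac u+O(u^2)\Bigr)\frac{du}u,\qquad
\chi=\chi_0\,u\Bigl(1-\frac ac u+O(u^2)\Bigr),\quad \chi_0\ne0 .
\]
Also $y\,d\varphi=\frac{ic}{2}u^{-2}(1+O(u^2))\,du$. The residue of $v\chi\,y\,d\varphi$ is thus $\frac i2\chi_0(cA_1-aA_2)$, which is non-zero by \eqref{eq:norm}.

The involution $(u,y)\mapsto(1/u,y)$ changes the signs of $\alpha$ and $y\,d\varphi$, and takes $v^*$ to $\bar A_1+\bar A_2u^{-1}$. So the second residue is a non-zero multiple of $c\bar A_1-a\bar A_2$.
\end{proof}

\subsection{Computation of the groupoid}

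The complex phase space has coordinates $e^{i\theta},u\in\C^*$ and $L,p\in\C$, with $D\neq0$. Let $Y_E$ be the level $H=E$, with the restriction $\Omega$ of the symplectic form and the Hamiltonian field $X$. Its equation can be written
\[
(Ip+JL)^2=-D\bigl(L^2+2I(V-E)\bigr),
\]
and $Y_E$ is irreducible because $V\neq E$.

\begin{theorem}\label{thm:groupoid}
For every $E\in\C$, the Galois groupoid on $Y_E$ is maximal.
\end{theorem}

\begin{proof}
Suppose that there is a non-constant differential invariant of order $k$.

\emph{The degeneration.} Multiplying the momenta by $s\neq0$ maps $Y_E$ and its foliation to the level
\[
T+s^2(V-E)=0
\]
and its foliation. The form $\Omega$ is multiplied by $s$. We compensate for this on frames by the substitution $(\xi,\eta)\mapsto(s\xi,\eta)$. The invariant becomes an invariant $f$ of the rescaled level, depending rationally on $s$.

For $L\neq0$ and $s$ small, we solve the equation of this level as $p=-K$, where
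\[
K=L\,\frac{J-y}{I}-s^2\,\frac{y\,(V-E)}{L}+O(s^4).
\]
With $\varphi$ as independent variable, the trajectories satisfy
\[
\frac{d\theta}{d\varphi}=\frac{\partial K}{\partial L},\qquad
\frac{dL}{d\varphi}=-\frac{\partial K}{\partial\theta}.
\]
These equations are holomorphic above the set $\Gamma^\circ\subset\Gamma$ where $u\ne0,\infty$ and $DI\ne0$.

Fix a base point of $\Gamma^\circ$ over $u=1$. On the corresponding part of the surface $u=1$ we use the coordinates $(L,\theta)\in U$, with $U$ as in Lemma \ref{lem:dense}. There $\Omega=dL\wedge d\theta$. The restriction of $f$ to this surface satisfies the hypotheses of Theorem \ref{thm:spec}. Let $\LL$ be the resulting Lie algebra.

Each loop $\gamma$ in $\Gamma^\circ$ gives a family of holonomy maps $g_s^\gamma$ that preserves $f$, and
\[
g_0^\gamma(L,\theta)=\Bigl(L,\ \theta+\oint_\gamma\alpha\Bigr).
\]
By Lemma \ref{lem:res}(1) and Theorem \ref{thm:spec}(1), $\LL$ is stable under a translation $\theta\mapsto\theta+\Theta$ with $|e^{i\Theta}|\neq1$.

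\emph{The first variation.} Let $\gamma$ go from the base point to a point near $Q$, turn once around $Q$, and come back. Normalise $\chi$ to be $1$ at the base point. By Lemma \ref{lem:res}(2), $g_0^\gamma=\mathrm{id}$.

Along $\gamma$ we replace $\theta$ by $\theta-\int\alpha$. This change is canonical and removes the first term of $K$. Hence $g_s^\gamma=\mathrm{id}+s^2X_F+O(s^4)$, where
\[
F=-\frac1L\oint_\gamma\bigl(v\chi\,e^{i\theta}+v^*\chi^{-1}e^{-i\theta}-E\bigr)\,y\,d\varphi
=\frac{\rho_+e^{i\theta}+\rho_-e^{-i\theta}+\rho_0}{L}.
\]
The $\rho$'s are constants, and $\rho_+\neq0$ by Lemma \ref{lem:res}(2). Theorem \ref{thm:spec}(2) gives $F\in\LL$.

The three terms of $F$ are eigenvectors of the translation by $\Theta$, with distinct eigenvalues $e^{i\Theta}$, $e^{-i\Theta}$ and $1$. Therefore $e^{i\theta}/L\in\LL$. A loop around $Q^*$ gives $e^{-i\theta}/L\in\LL$ in the same way. Now Lemma \ref{lem:dense} contradicts Theorem \ref{thm:spec}(3).
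\end{proof}

\subsection{Irreducibility}

The derivation is now $d/dt$, and all differential fields contain $\C$ as a field of constants. A solution $z$ with values in $Y_E$ is \emph{general} if $\trdeg_\C\C(z)=3$. By Theorems \ref{thm:bonnet} and \ref{thm:groupoid}, this holds for a general initial condition on $Y_E$.

\begin{definition}
A solution is \emph{reducible} if it is algebraic over the last field of a tower of differential fields $\C(t)=K_0\subset\dots\subset K_N$ in which each step has one of two forms:
\begin{enumerate}
\item $K_j$ has transcendence degree at most $1$ over $K_{j-1}$;
\item $K_j=K_{j-1}(g)$, where $g$ is a point of an algebraic group over $\C$ whose logarithmic derivative is defined over $K_{j-1}$.
\end{enumerate}
\end{definition}

The first form covers algebraic extensions and all first-order equations. The second covers linear systems and abelian functions. So this includes reducibility in the sense of Nishioka and Umemura, as recalled in \cite{CD}.

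\begin{proposition}\label{prop:notone}
If $z$ is a general solution and $K$ is a differential field, then $\trdeg_KK(z)\neq1$.
\end{proposition}

\begin{proof}
Suppose the contrary. We may take $K$ algebraically closed. The ideal $\mathfrak p$ of $z$ in $K\otimes\C[Y_E]$ defines a curve. It is stable under the derivation $\delta$ that extends $d/dt$ on $K$ and $X$ on $\C[Y_E]$.

Let $K'$ be the smallest field of definition of $\mathfrak p$ containing $\C$. It is finitely generated over $\C$, and we claim that it is a differential field. Choose a $\C$-basis $(b_i)$ of $\C[Y_E]$, and a subfamily $(b_j)$ that gives a $K$-basis modulo $\mathfrak p$. The coefficients of the relations $b_i\equiv\sum_j c_{ij}b_j$ generate $K'$. Applying $\delta$ to these relations and reducing modulo $\mathfrak p$ gives $dc_{ij}/dt\in K'$.

Write $K'=\C(B)$, and let $X_B$ be the corresponding rational vector field on $B$. We obtain an irreducible subvariety $W\subset B\times Y_E$ that is tangent to $X_B+X$, dominates $Y_E$, and has curves $W_b$ as general fibres over $B$. These curves are not tangent to $X$, since a general trajectory of $X$ is Zariski dense.

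Let $\mathcal J_k$ be the variety of $k$-jets of smooth curves through $0$ in $\C^2$. It has dimension $k$. The group $G_k$ acts transitively on it, because $G_k$ contains $SL_2$ and the shears $(\xi,\eta)\mapsto(\xi,\eta+h(\xi))$ with $h(0)=0$.

Take a general point $(b,x)\in W$ and a frame $r$ at $x$. Project the germ of $W_b$ at $x$ along the trajectories of $X$ to the surface $u=u(x)$, and read the image in the chart $r$. This defines a rational map
\[
j:W\times_{Y_E}P_k(Y_E)\dashrightarrow\mathcal J_k .
\]
It is $G_k$-equivariant, hence dominant. It is constant along the flow of $X_B+X(u)X_k$, because the flow of $X$ carries the curves $W_b$ to one another without changing their projections.

A general fibre of $j$ has dimension $\dim P_k(Y_E)+\dim W-3-k$. For large $k$ this is less than $\dim P_k(Y_E)$. A general trajectory of $X_k$ then lies in the image of such a fibre, and is not Zariski dense. This contradicts Theorems \ref{thm:bonnet} and \ref{thm:groupoid}.
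\end{proof}

\begin{corollary}\label{cor:irred}
For every $E\in\C$, no general solution on $Y_E$ is reducible.
\end{corollary}

\begin{proof}
Suppose that a general solution $z$ is reducible. Let $j$ be the first index such that $z$ is algebraic over $K_j$; then $j\ge1$. Let $K$ be the algebraic closure of $K_{j-1}$. Proposition \ref{prop:notone} gives $\trdeg_KK(z)\ge2$, so the $j$-th step is of the second form.

Take a copy $h$ of $g$ such that $K(h)$ is algebraically disjoint from $K(g,z)$ over $K$. The transcendence degree of $z$ over $K(h)$ is still at least $2$. Since $g$ and $h$ have the same logarithmic derivative, $K(h,g)$ is generated over $K(h)$ by finitely many constants. Adjoin them one at a time. The transcendence degree of $z$ drops by at most $1$ at each step and ends at $0$. It therefore takes the value $1$ over some differential field, contrary to Proposition \ref{prop:notone}.
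\end{proof}

\section{Real-analytic first integrals}

A real-analytic first integral has no controlled behaviour as $E\to\infty$, so it has no leading term. We first replace it by a canonical first integral that can be specialised. We then show that the limit is incompatible with Lemma \ref{lem:res}.

\subsection{The separatrices and Moser's integral}

Multiplying the momenta by $\sqrt\e$, where $\e=1/2E$, maps the real level $H=E$ to
\[
N_\e=\{T+\e V=\tfrac12\}.
\]
This level is connected for small $\e$.

On $N_0$ the function $L$ is a first integral, and $L^2=I-D\dot\varphi^2$ by \eqref{eq:vel}. Put $L_0=\sqrt{a+b-2c}$. The set $\mathcal S=N_0\cap\{L=L_0\}$ is the product of the $\theta$-circle with the figure eight
\[
\mathcal E:\quad D\dot\varphi^2=2c(1+\cos\varphi).
\]
The node $\varphi=\pi$, $\dot\varphi=0$ is a non-degenerate saddle of $L$. Above it lies a periodic orbit $o_0$, on which $\dot\theta=1/L_0$. The linearised equation along $o_0$ is $\ddot x=c\,x/(ab-c^2)$. So $o_0$ is hyperbolic with positive multipliers, and it continues to a hyperbolic orbit $o_\e\subset N_\e$. The rest of $\mathcal S$ consists of two cylinders of orbits homoclinic to $o_0$, the separatrices.

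The return map to the section $\theta=0$ near $o_\e$ preserves area and is analytic in $\e$. We apply Moser's theorem to it (\cite{Mo}; see also \cite[\S23]{SM}).

\begin{theorem}[Moser]
Near a hyperbolic fixed point, a real-analytic family of area-preserving maps takes the form
\begin{equation}\label{eq:moser}
(\xi,\eta)\mapsto(\Lambda\xi,\Lambda^{-1}\eta),\qquad \Lambda=\Lambda(\xi\eta,\e),\quad |\Lambda(0,0)|>1,
\end{equation}
in local coordinates $(\xi,\eta)$ that are analytic jointly in the point and in $\e$.
\end{theorem}

The analytic dependence on $\e$ comes with Moser's proof. The coefficients of the normalising series are holomorphic in $\e$. Their majorant depends only on a bound for the map on a polydisc and on a lower bound for $|\Lambda(0,\e)|-1$, so it is uniform for small complex $\e$.

\begin{lemma}\label{lem:fn}
For fixed $\e$, a meromorphic germ $F\neq0$ invariant under \eqref{eq:moser} is a meromorphic function of $\xi\eta$.
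\end{lemma}

\begin{proof}
The map permutes the finitely many branches of the divisor of $F$. A branch other than the axes has an expansion $\eta=\beta\xi^\rho+\cdots$ with $\beta\ne0$ and $\rho>0$. The map multiplies $|\beta|$ by $|\Lambda(0,\e)|^{-1-\rho}$, so such a branch cannot be periodic.

Hence $F=\xi^m\eta^nG$ with $G$ a unit. Invariance of the leading term gives $m=n$, so $G$ is invariant. Let $G_j$ be the sum of the terms $\xi^k\eta^l$ of $G$ with $k-l=j$. Then $(\Lambda^j-1)G_j=0$, and so $G=G_0$.
\end{proof}

The function $\xi\eta$ extends along the flow to a first integral $\cI$ near $o_\e$, analytic in $\e$. For $\e=0$, Lemma \ref{lem:fn} shows that $L-L_0$ is a function of $\xi\eta$. This function is invertible because the saddle is non-degenerate. Composing $\cI$ with it, we may assume that
\[
\cI=L-L_0\quad\text{for }\e=0 .
\]
The zero set of $\cI$ is the union of the local stable and unstable manifolds of $o_\e$.

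\subsection{Specialisation of an analytic first integral}

\begin{proposition}\label{prop:R}
Suppose that $N_\e$ carries a non-constant meromorphic first integral for a sequence of positive values of $\e$ tending to $0$. Then there is an analytic function $R(\varphi,\dot\varphi)$ on a neighbourhood of $\mathcal E$ such that, along the flow on $N_0$,
\begin{equation}\label{eq:R}
\frac{dR}{dt}+i\dot\theta R=v .
\end{equation}
\end{proposition}

\begin{proof}
Fix one of the two separatrices. It meets the section $\varphi=0$ transversally along the circle $L=L_0$. Near this circle, $(L,\theta)$ are coordinates on the section in $N_\e$.

Flowing backwards, respectively forwards, for a large fixed time takes the circle into the domain of $\cI$. Pulling back $\cI$ gives two functions $\cI^u$ and $\cI^s$, analytic in $(L,\theta,\e)$ on a fixed neighbourhood of the circle and of $\e=0$. Both equal $L-L_0$ for $\e=0$. Their zero sets are graphs $L=L^u(\theta)$ and $L=L^s(\theta)$, which lie in the unstable and stable manifolds of $o_\e$.

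The form $L\,d\theta+p\,d\varphi$ is closed on these manifolds, and each graph is homologous to $o_\e$ within its manifold. Hence $\oint L^ud\theta=\oint L^sd\theta$, and the two graphs meet at some point $z$.

Let $F$ be a non-constant meromorphic first integral on $N_\e$. By Lemma \ref{lem:fn}, $F=\Phi(\cI)$ near $o_\e$, where $\Phi$ is a non-constant meromorphic germ at $0$. Replacing $F$ by $1/F$ if necessary and subtracting a constant, we may write $\Phi=\psi^m$ with $\psi$ a local coordinate at $0$.

The orbit of $z$ tends to $o_\e$ in both directions of time. Therefore
\[
\psi(\cI^u)^m=F=\psi(\cI^s)^m\quad\text{near }z,
\]
and $\psi(\cI^u)=\zeta\,\psi(\cI^s)$ for a root of unity $\zeta$. Differentiating at $z$ gives $\partial_L\cI^u=\zeta\,\partial_L\cI^s$. Both derivatives are real and close to $1$, so $\zeta=1$. Thus $\cI^u=\cI^s$ near $z$, and by analyticity on the whole domain for this value of $\e$.

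This holds for a sequence of values of $\e$ tending to $0$, so $\cI^u=\cI^s$ identically in $\e$. The same is true on the other separatrix. Hence $\cI$ extends to a single-valued first integral near $\mathcal S$, analytic in $\e$ at $\e=0$.

We extend it off the level by scaling. With $h=T+\e V$, and $q$, $P$ the positions and momenta, put
\[
G(q,P,\e)=\sqrt{2h}\,\Bigl(L_0+\cI\bigl(q,\ P/\sqrt{2h},\ \e/2h\bigr)\Bigr).
\]
This is a first integral of $h$, of the form $G=L+\e G_1+O(\e^2)$. Since $\dot L=-\e\,\partial V/\partial\theta$, along the flow of $T$ we have
\[
\frac{dG_1}{dt}=\frac{\partial V}{\partial\theta}=iv\,e^{i\theta}-iv^*e^{-i\theta}.
\]
Let $iR$ be the coefficient of $e^{i\theta}$ in the Fourier series of $G_1$ on $N_0$. Then $R$ satisfies \eqref{eq:R}.
\end{proof}

\subsection{The limit equation has no solution}

\begin{proposition}\label{prop:noR}
Equation \eqref{eq:R} has no analytic solution on a neighbourhood of $\mathcal E$.
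\end{proposition}

\begin{proof}
Suppose that $R$ is a solution, and extend it holomorphically to a complex neighbourhood of $\mathcal E$. We will continue a consequence of its existence from $L=L_0$ to $L=\infty$.

\emph{Step 1: the curves.} For $L\in\C^*$, let $\Gamma_L$ be the double cover $w^2=D(I-L^2)$ of the $u$-line, where $w=D\dot\varphi$. By \eqref{eq:vel}, equation \eqref{eq:R} restricts on $\Gamma_L$ to
\begin{equation}\label{eq:RL}
dR+iR\,d\theta=v\,dt,\qquad dt=\frac{D\,d\varphi}{w},\qquad d\theta=\frac{L\,dt+J\,d\varphi}{I}.
\end{equation}
Assume that $L^2$ lies outside the segment $[a+b-2c,\,a+b+2c]$. Then $I=L^2$ has exactly one root $u_L$ in the open unit disc, and the unit circle has two closed lifts $\delta_\pm$ to $\Gamma_L$. Equation \eqref{eq:RL} is regular above every point of the closed unit disc where $u\ne0$ and $DI\neq0$. This includes the ramification point above $u_L$, provided that $D(u_L)\neq0$.

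Choose $r>0$ such that $DI$ has no zero in $0<|u|\le r$, and let $\mu$ be the circle $|u|=r$. Choose a simple arc $\kappa$ from $-1$ to $0$, contained in the open unit disc except for its origin, and avoiding the zeros of $DI$. We take it to consist of an arc $\kappa_1$ that ends at its first point on $\mu$, followed by a radius.

Let $u_L$ travel along $\kappa$, with $L=\sqrt{I(u_L)}$ varying continuously from $L_0$. As $u_L\to0$ we have $L\to\infty$ and $u_L\sim c/L^2$.

For large $|L|$, above the unit circle, $\kappa_1$ and $\mu$, the two sheets are $w=Ly\,(1-I/L^2)^{1/2}$, for the two branches of $y$. On them
\begin{equation}\label{eq:inf}
L\,dt=-\frac{y\,d\varphi}{(1-I/L^2)^{1/2}},\qquad
d\theta=\Bigl(J-\frac{y}{(1-I/L^2)^{1/2}}\Bigr)\frac{d\varphi}{I}.
\end{equation}
The equation satisfied by $\tilde R=LR$ is thus holomorphic in $1/L$ at $0$. Its limit is the equation
\begin{equation}\label{eq:lim}
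d\tilde R+i\tilde R\,\alpha=-v\,y\,d\varphi
\end{equation}
on $\Gamma$.

By Lemma \ref{lem:res}(1), the monodromy of the homogeneous equation along $\delta_\pm$ differs from $1$ at $L=\infty$. It is therefore not identically $1$ along our path. Apart from isolated values of $L$, equation \eqref{eq:RL} has a unique solution $R_\pm$ that is single-valued along $\delta_\pm$. This solution is meromorphic in $L$, and $LR_\pm$ is single-valued and holomorphic in $L$ near $\infty$.

\emph{Step 2: a matching condition.} Let $\kappa_L$ be the part of $\kappa$ from $-1$ to $u_L$. Its two lifts start on $\delta_+$ and $\delta_-$, and both end at the ramification point above $u_L$. Consider the condition
\begin{itemize}
\item[$(*)$] the continuations of $R_+$ and $R_-$ along these lifts agree at the ramification point.
\end{itemize}
When $u_L$ is close to $-1$, the part of $\Gamma_L$ above a thin annulus around the unit circle lies in the domain of $R$, and this annulus contains $\kappa_L$. By uniqueness, $R_+$ and $R_-$ are restrictions of $R$, so $(*)$ holds.

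Condition $(*)$ is an equality of two meromorphic functions of $L$. It therefore persists along the whole path. It also persists under any further continuation in $L$ near $\infty$, if the arc is dragged along with its endpoint.

\emph{Step 3: turning around $L=\infty$.} Fix $L$ large, and write $\kappa_L$ as $\kappa_1$ followed by $\kappa_2$. Let $\mathbb A_\pm$ be the affine lines of germs of solutions of \eqref{eq:RL} on the two sheets at the end of $\kappa_1$. We regard $R_\pm$ as points of $\mathbb A_\pm$.

Continuation along $\mu$ gives affine maps $M_\pm$ of $\mathbb A_\pm$, with linear parts $\lambda_\pm$. Matching at the ramification point along $\kappa_2$ gives an affine isomorphism $\tau:\mathbb A_+\to\mathbb A_-$. Condition $(*)$ says that $\tau R_+=R_-$.

Let $L$ make $n$ turns on a large circle. The points $R_\pm$ return to themselves. The point $u_L$ makes $-2n$ turns around $0$, so $\kappa_2$ is dragged to $\mu^{-2n}$ followed by $\kappa_2$. Hence
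\[
\tau M_+^{2n}R_+=M_-^{2n}R_-\qquad\text{for all }n\in\Z .
\]
Put $e_\pm=M_\pm^2R_\pm-R_\pm$, so that $M_\pm^4R_\pm-R_\pm=(1+\lambda_\pm^2)e_\pm$. The cases $n=0,1$ show that the linear part of $\tau$ sends $e_+$ to $e_-$. The case $n=2$ then gives
\begin{equation}\label{eq:key}
(\lambda_+^2-\lambda_-^2)\,e_-=0 .
\end{equation}

We claim that $\lambda_+/\lambda_-$ is not constant in $L$. We have $\lambda_\pm=\exp(-i\oint_\mu d\theta)$ on the two sheets. By \eqref{eq:inf},
\[
\frac{\lambda_+}{\lambda_-}=\exp\Bigl(2i\oint_\mu\frac{y\,d\varphi}{I\,(1-I/L^2)^{1/2}}\Bigr),
\]
with $y$ taken on the sheet $+$. The coefficient of $L^{-4}$ in the integral is $\frac38\oint_\mu yI\,d\varphi$. By \eqref{eq:y}, the constant term of the Laurent series of $yI$ in $u$ is $\pm(c^2-ab)$, which is not zero. This proves the claim.

It now follows from \eqref{eq:key} that $e_-=0$, and hence $e_+=0$, for all large $L$.

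\emph{Step 4: the limit.} Let $L\to\infty$. The functions $LR_\pm$ converge to solutions of \eqref{eq:lim} that are unchanged after two turns along $\mu$. On one of the two sheets, $\mu$ is a small circle around $Q$. There $\chi$ is single-valued, and \eqref{eq:lim} reads
\[
d(\tilde R\chi)=-v\chi\,y\,d\varphi .
\]
So the residue of $v\chi\,y\,d\varphi$ at $Q$ vanishes. This contradicts Lemma \ref{lem:res}(2).
\end{proof}

\subsection{Non-integrability}

\begin{theorem}\label{thm:analytic}
There is $E_0$ such that, for every $E>E_0$, every real-analytic or meromorphic first integral on the real level $H=E$ is constant.
\end{theorem}

\begin{proof}
Otherwise the hypothesis of Proposition \ref{prop:R} holds, and its conclusion contradicts Proposition \ref{prop:noR}.
\end{proof}

\begin{corollary}\label{cor:class}
The double pendulum \eqref{eq:DP} has a real-analytic or meromorphic first integral independent of $H$ if and only if $c=0$ or $V=0$.
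\end{corollary}

\begin{proof}
If $c=0$, the energy of either pendulum is such an integral. If $V=0$, so is $L$. In the other cases, let $F$ be a meromorphic first integral on the real phase space. By Theorem \ref{thm:analytic}, $F$ is constant on each level $H=E>E_0$ that is not contained in its polar set. Hence $dF\wedge dH=0$ on an open set, and therefore everywhere.
\end{proof}

A meromorphic function on the complex phase space restricts to a meromorphic function on the real one. The corollary thus also excludes complex meromorphic first integrals.

\end{document}
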